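\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Disc}{\operatorname{Disc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Almost all fields are not monogenic]{Almost all cubic, quartic and quintic fields\\ are not monogenic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $100\%$ of the number fields of degree $3$, $4$ or $5$, ordered by discriminant, have no power integral basis. As a consequence, the integers of the form $y^2-x^3$ have density zero.
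\end{abstract}

\maketitle

\section{Introduction}

Whether a ring of integers can be generated by one element is among the oldest questions of algebraic number theory. A number field $K$ is called \emph{monogenic} if $\cO_K=\ZZ[\theta]$ for some $\theta$. Quadratic and cyclotomic fields have this property. The first field shown to lack it was the following.

\begin{theorem}[Dedekind, 1878]
The cubic field generated by a root of $x^3-x^2-2x-8$ is not monogenic.
\end{theorem}

Dedekind's obstruction is a local one at the prime $2$, and Hasse later asked for a characterization of all monogenic fields. For any given field the matter is decidable, by a result that rests on Baker's method (see \cite{Gy} and \cite[Chapter 6]{EG}).

\begin{theorem}[Gy\H{o}ry, 1974]\label{gyory}
For each $n\geq 2$ there is $c>0$ such that the conjugates of an algebraic integer of degree $n$ and discriminant $D$ satisfy
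\[
\max_{i,j}|\theta_i-\theta_j|\leq \exp(c|D|^{c}).
\]
\end{theorem}

This does not tell us how often a generator exists. Let $N_n(X)$ be the number of isomorphism classes of fields of degree $n$ with $|\Disc K|\leq X$, and let $M_n(X)$ count the monogenic ones among them.

\begin{question}\label{Q}
Let $n\geq 3$. Is it true that $M_n(X)=o(N_n(X))$?
\end{question}

The answer is widely expected to be yes; see \cite{ABS1,ABS2}. Bhargava, Shankar and Wang \cite{BSW} proved that $M_n(X)\gg X^{1/2+1/n}$ and conjectured that this is the true order. For $n=3,4,5$ one knows that $N_n(X)$ is asymptotic to a positive multiple of $X$ \cite{DH,CDO,Bq,Bqq}, and local obstructions rule out a positive proportion of fields. Alp\"oge, Bhargava and Shnidman \cite{ABS1,ABS2} showed that a positive proportion of cubic and of quartic fields fail to be monogenic without any local obstruction. To our knowledge no published result goes beyond a positive proportion. We answer Question \ref{Q} in all three degrees.

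\begin{theorem}\label{main}
For $n\in\{3,4,5\}$ we have $M_n(X)=o(X)$.
\end{theorem}

By an \emph{$S_n$-field} we mean a field of degree $n$ whose Galois closure has group $S_n$. For an order $R$ in such a field, let $m(R)$ be the least value of the index $[R:\ZZ[\theta]]$. We in fact show that this index is almost always large.

\begin{theorem}\label{index}
Let $n\in\{3,4,5\}$. There is $\delta>0$ such that only $o(X)$ isomorphism classes of orders $R$ in $S_n$-fields satisfy $|\Disc R|\leq X$ and $m(R)\leq X^{\delta}$.
\end{theorem}

The case $n=3$ has a consequence for Mordell's equation. The analogue for families of cubic twists is due to Chan \cite{Ch}.

\begin{corollary}\label{mordell}
Only $o(X)$ integers $k$ with $|k|\leq X$ are of the form $y^2-x^3$ with $x,y\in\ZZ$.
\end{corollary}

These results come from a theorem that holds in every degree. Let $n\geq3$, $r=n-1$ and $v=(v_1,\dots,v_N)$. A \emph{graded family of rank $n$} is a commutative $\ZZ[v]$-algebra $\cR$ with a basis $1,\omega_1,\dots,\omega_r$ such that
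\[
\omega_a\omega_b=c_{ab}^0(v)+\sum_{j=1}^r c_{ab}^j(v)\,\omega_j,
\]
where, for some $e\geq1$, the $c_{ab}^0$ are forms of degree $2e$ and the other $c_{ab}^j$ are forms of degree $e$. Its discriminant $\Delta(v)$ is a form of degree $2er$. Each $v\in\ZZ^N$ gives a ring $R_v$, and we call $v$ \emph{generic} if $R_v$ is an order in an $S_n$-field.

\begin{theorem}\label{family}
Let $\cR$ be a graded family whose discriminant is not a constant multiple of a square in $\QQ[v]$. There is $\delta>0$ such that
\[
\#\{v\in\ZZ^N:\ |v|\leq H,\ v \textnormal{ generic},\ m(R_v)\leq H^{\delta}\}\ll H^{N-\delta}.
\]
\end{theorem}

For example, the rings attached to binary forms of degree $n$ \cite{BM} make up such a family, with $e=1$. Hence almost none of them is monogenic, for any $n\geq3$. Question \ref{Q} itself remains open for $n\geq6$, where we have no family containing all fields.

We remark that a cubic ring is monogenic exactly when a certain Thue equation is soluble, and that the quartic problem also leads to Thue equations \cite{GPP}. Akhtari and Bhargava \cite{AB} proved that a positive proportion of Thue equations are locally but not globally soluble. A density zero statement for Thue equations is announced in the preprint \cite{Pre}. It would imply the case $n=3$ of Theorem \ref{main}; we have not verified it and do not use it. For $n=5$ the relevant equation has degree $10$ in four unknowns, and we know of no reduction to Thue equations.

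\subsection{Outline of the proof}\label{outline}
Let $\cR$ be as in Theorem \ref{family}. We may assume that a generic vector exists, and we fix one, say $w$. Put $\nu=n(n-1)/2$. For $\theta=\sum x_a\omega_a$, let $I(v;x)$ be the determinant of $1,\theta,\dots,\theta^r$ in the given basis, so that $|I(v;x)|=[R_v:\ZZ[\theta]]$ when this is finite. It is an integral polynomial, homogeneous of degree $\nu$ in $x$ and of degree $e(\nu-r)>0$ in $v$.

The difficulty is that a solution of $I(v;x)=\pm1$ may be exponentially large, so the solutions cannot be enumerated. Instead we compare the solutions belonging to different rings along a short progression $u+tw$.

Let $\cE$ be the set of $v\in\ZZ^N$ with at least one of the following properties:
\begin{enumerate}
\item $\Delta(v+zw)$ is a square in $\CC[z]$.
\item $\Delta(v+zw)$ has a complex zero with $|z|\leq 2H^{1/2}$.
\item $\Delta(v)=\kappa y^2$ for integers $\kappa,y$ with $0<|\kappa|\leq H^{1/5}$.
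\end{enumerate}
Fix $u\in\ZZ^N\setminus\cE$ with $|u|\leq2H$, and write $\Delta(z)=\Delta(u+zw)$. On the disc $|z|<2H^{1/2}$ the algebra $\cR$, specialized at $u+zw$, is \'etale. It therefore has $n$ homomorphisms $\sigma_1,\dots,\sigma_n$ to the ring of holomorphic functions on the disc. For $x\in\CC^r$ put
\[
L_{ij}(z,x)=\sum_{a=1}^r x_a\bigl(\sigma_i\omega_a(z)-\sigma_j\omega_a(z)\bigr).
\]

We use parameters $\eta,\delta\in(0,1)$ and an integer $J\geq5$, and we set
\[
\tau=\eta/J,\qquad \ell=H^{\tau}.
\]
An integer $t\in[1,\ell]$ is \emph{admissible} if $u+tw$ is generic, lies outside $\cE$, and $m_t=m(R_{u+tw})$ is at most $H^\delta$. For such $t$ choose $x_t\in\ZZ^r$ with $|I(u+tw;x_t)|=m_t$. By minimality $x_t$ is primitive. Put
\[
d_{ij}(t)=|L_{ij}(t,x_t)|,\qquad d(t)=\max_{i<j}d_{ij}(t).
\]
The \emph{scale} of $t$ is the least number $\Lambda=2^a\log H$, with $a\in\ZZ_{\geq0}$, such that $\log d(t)\leq\Lambda$. Two admissible integers have the same \emph{type} if they have the same scale $\Lambda$ and the same values of $\lfloor \log d_{ij}/(\eta\Lambda)\rfloor$ for all $i<j$.

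There are only $O_\eta(\log H)$ types, so it suffices to bound the size of each. We do this in three steps. The first merges $J$ solutions of one type into a single polynomial that is almost a solution on the whole disc $|z|\leq\ell$.

\begin{proposition}\label{interp}
There is a constant $C\geq1$ such that for each $\eta\in(0,1)$ one can choose $J$ with the following property. If a type of scale $\Lambda$ has at least $J$ members, then there is a non-zero $b\in\ZZ[z]^r$, of degree less than $J\Lambda/\log H$ and with coefficients at most $\exp(C\Lambda)$ in absolute value, such that
\begin{equation}\label{near}
|L_{ij}(z,b(z))|\leq \exp(C\eta\Lambda)\,d_{ij}(t)
\end{equation}
for all $i<j$, all complex $|z|\leq\ell$ and all $t$ of this type.
\end{proposition}

From then on $J$ is the integer given by this proposition. When the scale is large, a Wronskian shows that $b$ cannot exist.

\begin{proposition}\label{large}
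There is a constant $C'\geq1$ such that, if $\eta$ is sufficiently small, then every type with at least $J$ members has scale at most $C'\log H$.
\end{proposition}

When the scale is small, ramification forces every solution of the type to be proportional to a value of $b$, and there are few such values.

\begin{proposition}\label{small}
If $\eta$ and $\delta$ are sufficiently small in terms of $\cR$ and $w$, then every type has $O_{\eta,\delta}(H^{2\delta})$ members.
\end{proposition}

After some preparation in Section \ref{prelim}, we prove these propositions in Sections \ref{secinterp}, \ref{seclarge} and \ref{secsmall}, and we deduce the theorems in Section \ref{final}. The construction of $b$ belongs to the tradition of Thue and Siegel, as developed for $G$-functions by Bombieri \cite{Bom}. The Wronskian argument is a simple case of Shidlovskii's \cite{Sh}. The idea of placing all points of a short interval on one auxiliary curve is that of Bombieri and Pila \cite{BP}.

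\medskip
\noindent\textit{Conventions and notation.} We write $|\cdot|$ for the maximum norm. The letters $C,C',C_1,C_2$ and all implied constants depend only on $\cR$ and $w$, unless subscripts indicate otherwise. In particular they do not depend on $u$, $\eta$, $J$ or $\delta$. The number $H$ is always large in terms of $\cR$, $w$, $\eta$, $J$ and $\delta$.

\section{Preliminary estimates}\label{prelim}

We begin by showing that $\cE$ is negligible.

\begin{lemma}\label{exc}
The number of $v\in\cE$ with $|v|\leq2H$ is $O(H^{N-1/4})$.
\end{lemma}

\begin{proof}
Let $\Delta_0$ be the product of the distinct irreducible factors of $\Delta$. None of them vanishes at $w$, and one of them divides $\Delta$ to an odd power. The discriminant of $\Delta_0(v+zw)$ with respect to $z$ is a non-zero polynomial in $v$. Wherever it does not vanish, $\Delta(v+zw)$ has a zero of odd order. Hence (1) holds for $O(H^{N-1})$ vectors.

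The other vectors lie in $O(H^{N-1})$ progressions $v+tw$, with $|v|\leq2H$ and $t\ll H$, on which (1) fails. On each progression (2) holds for $O(H^{1/2})$ values of $t$.

For (3) we use a theorem of Heath-Brown \cite[Theorem 15]{HB}. It states that an absolutely irreducible integral curve has
\[
\ll V^{\varepsilon}\exp(\log B_1\log B_2/\log V)
\]
integer points with $|t|\leq B_1$ and $|y|\leq B_2$. Here $V$ is the largest value at $(B_1,B_2)$ of a monomial occurring in the equation, and the implied constant depends only on the degree and $\varepsilon$. Apply this to $\kappa y^2=\Delta(v+tw)$ with $B_1\asymp H$ and $B_2=H^{er+1}$. Since $V\geq B_2^2$, each $\kappa$ contributes $O_\varepsilon(H^{1/2+\varepsilon})$ values of $t$. Summing over $\kappa$ gives $O(H^{3/4})$ values on each progression.
\end{proof}

Next we record the basic properties of the forms $L_{ij}$. The leading coefficient of $\Delta(z)$ is the non-zero integer $\Delta(w)$. As $u\notin\cE$, it follows that
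\begin{equation}\label{Dlow}
|\Delta(z)|\geq1\qquad(|z|\leq H^{1/2}).
\end{equation}
The $j$th coefficient of the characteristic polynomial of $\omega_a$ is a form of degree $je$. So the coefficients of $L_{ij}(z,\cdot)$ are $O(H^e)$ on the same disc. Vandermonde's identity gives
\begin{equation}\label{vand}
I(u+zw;x)^2\Delta(z)=\prod_{i<j}L_{ij}(z,x)^2.
\end{equation}
If $\cT$ is a spanning tree on $\{1,\dots,n\}$, then the forms indexed by its edges are obtained from $L_{1n},\dots,L_{rn}$ by a unimodular substitution. Therefore
\begin{equation}\label{treedet}
\det\bigl(L_{ij}(z,\cdot)\bigr)_{ij\in\cT}=\pm\Delta(z)^{1/2}.
\end{equation}

\begin{lemma}\label{sizes}
Let $t$ be admissible of scale $\Lambda$. Then
\[
1\leq\prod_{i<j}d_{ij}(t)\leq H^{O(1)},\qquad \exp(-\nu\Lambda)\leq d_{ij}(t)\leq\exp(\Lambda),
\]
and also $|x_t|\leq\exp(O(\Lambda))$ and $\Lambda\leq H^{O(1)}$. The number of types is $O_\eta(\log H)$.
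\end{lemma}

\begin{proof}
By \eqref{vand} the product equals $m_t|\Delta(t)|^{1/2}$. This gives the first pair of inequalities, and the second pair follows. The bound for $x_t$ comes from Cramer's rule with \eqref{Dlow} and \eqref{treedet}. The element with coordinates $x_t$ has discriminant $m_t^2\Delta(t)$, so Theorem \ref{gyory} gives $\Lambda\leq H^{O(1)}$. Thus there are $O(\log H)$ scales, each with $O_\eta(1)$ types.
\end{proof}

The next lemma lets us move a solution along the line while keeping its conjugate differences fixed.

\begin{lemma}\label{conn}
There are a power $Q$ of $\Delta$ and an $r\times r$ matrix $\Gamma$ over $\ZZ[v]$, depending only on $\cR$ and $w$, with the following properties. Write $Q(z)$ and $\Gamma(z)$ for their values at $u+zw$, and put $\nabla x=x'+Q^{-1}\Gamma x$.
\begin{enumerate}
\item For every holomorphic vector $x(z)$ we have
\[
\frac{d}{dz}L_{ij}(z,x(z))=L_{ij}(z,\nabla x(z)).
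\]
\item Let $t$ be admissible of scale $\Lambda$, and let $1\leq T\leq\Lambda$ be an integer. Let $f$ solve $\nabla f=0$ with $f(t)=x_t$. There is a non-zero integer $q$ with $|q|\leq H^{O(T-1)}$ such that the first $T$ Taylor coefficients of $qf$ at $t$ are integral vectors of size at most $H^{O(T-1)}|x_t|$.
\end{enumerate}
\end{lemma}

\begin{proof}
The algebra $\cR[1/\Delta]$ is \'etale over $\ZZ[v][1/\Delta]$. Hence the derivation $\partial=\sum w_i\,\partial/\partial v_i$ extends uniquely to it, and $\sigma_i\circ\partial=\frac{d}{dz}\circ\sigma_i$ for each $i$. Choose $Q$ and $\Gamma$ so that $\partial\omega_a-Q^{-1}\sum_j\Gamma_{ja}\omega_j$ is a multiple of the basis element $1$. Such multiples cancel in $\sigma_i-\sigma_j$, which proves (1).

For (2), induction gives $Q^jf^{(j)}=M_jf$, where $M_0$ is the identity and
\[
M_{j+1}=Q\,\partial M_j-j(\partial Q)M_j-M_j\Gamma .
\]
For $j\geq1$ the entries of $M_j$ are integral polynomials in $v$ of degree $O(j)$, and the absolute values of their coefficients sum to at most $(O(j))^j$. Take $q=(T-1)!\,Q(t)^{T-1}$. The bounds follow because $T\leq H^{O(1)}$ by Lemma \ref{sizes}.
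\end{proof}

\section{Proof of Proposition \ref{interp}}\label{secinterp}

Let $t_1,\dots,t_J$ be distinct members of a type of scale $\Lambda$, and put
\[
T=\max\{1,\lfloor\eta\Lambda/\log H\rfloor\}.
\]
Since $\Lambda\geq\log H$ and $2\ell\leq H^{2\eta/J}$, we have
\begin{equation}\label{T1}
\frac{\eta\Lambda}{2\log H}\leq T\leq\frac{\Lambda}{\log H},\qquad H^{T-1}\leq\exp(\eta\Lambda),
\end{equation}
and
\begin{equation}\label{T2}
(2\ell)^{JT}\leq\exp(2\eta\Lambda),\qquad JT\leq\exp(\eta\Lambda).
\end{equation}
Let $f_k$ and $q_k$ be given by Lemma \ref{conn} for $t_k$ and $T$. Then $|q_k|\leq\exp(O(\eta\Lambda))$, and the first $T$ Taylor coefficients of $q_kf_k$ have size at most $\exp(O(\Lambda))$.

\subsection{The construction}
Put
\[
P(z)=\prod_{k=1}^J(z-t_k)^T,\qquad P_k(z)=\frac{P(z)}{(z-t_k)^T},\qquad c_k(z)=\sum_{j=0}^{T-1}c_{kj}(z-t_k)^j,
\]
where the $JT$ integers $c_{kj}$ are to be determined. Let $y_k\in\ZZ[z]^r$ be the Taylor polynomial of degree less than $T$ of $q_kc_kf_k$ at $t_k$. Define
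\[
b=\sum_{k=1}^JP_ky_k\in\ZZ[z]^r .
\]
Then $\deg b<JT$, and
\begin{equation}\label{cong}
b\equiv q_kc_kP_kf_k\pmod{(z-t_k)^T}\qquad(1\leq k\leq J).
\end{equation}
As $P_k(t_k)\neq0$ and $f_k(t_k)\neq0$, this shows that $b\neq0$ unless every $c_{kj}$ vanishes.

By \eqref{T2}, each coefficient of each entry of $b$ is an integral linear form in the $c_{kj}$ whose coefficients are at most $\exp(C_1\Lambda)$. Let $A\geq1$ be a constant to be fixed below, and let $S=\lceil A\Lambda/\log H\rceil$. We require that
\begin{equation}\label{deg}
\deg b<JT-S,
\end{equation}
which amounts to $rS$ linear equations. Choose
\[
J\geq 8rA(C_1+1)/\eta^2 .
\]
By \eqref{T1} we have $rS/(JT)\leq4rA/(J\eta)\leq1/2$, and hence
\[
\frac{rS}{JT-rS}\leq\frac{\eta}{C_1+1}.
\]
Siegel's lemma now gives a non-zero integer solution of \eqref{deg} with
\[
|c_{kj}|\leq\bigl(JT\exp(C_1\Lambda)\bigr)^{rS/(JT-rS)}\leq\exp(\eta\Lambda).
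\]
The coefficients of the resulting $b$ are at most $\exp((C_1+2)\Lambda)$.

\subsection{The estimate}
Fix $i<j$ and a member $t$ of the type. Let $\rho=H^{1/2}$. On the circle $|z|=\rho$ we have $|P(z)|\geq(\rho/2)^{JT}$, so \eqref{T2} and \eqref{deg} give
\[
\left|\frac{L_{ij}(z,b(z))}{P(z)}\right|\ll H^e\,JT\exp((C_1+2)\Lambda)\,2^{JT}\rho^{-S}.
\]
The left side is therefore at most $\exp(C_2\Lambda-A\Lambda/2)$, where $C_2$ does not depend on $A$. We fix $A=2(C_2+\nu)$. Lemma \ref{sizes} then yields
\begin{equation}\label{circle}
|L_{ij}(z,b(z))/P(z)|\leq\exp(-\nu\Lambda)\leq d_{ij}(t)\qquad(|z|=\rho).
\end{equation}

By Lemma \ref{conn}(1), the function $L_{ij}(z,f_k(z))$ is a constant $\lambda_k$. Since $t_k$ and $t$ have the same type,
\[
|\lambda_k|=d_{ij}(t_k)\leq\exp(\eta\Lambda)\,d_{ij}(t).
\]
It follows from \eqref{cong} that
\[
\varphi(z)=\frac{L_{ij}(z,b(z))}{P(z)}-\sum_{k=1}^J\frac{q_k\lambda_kc_k(z)}{(z-t_k)^T}
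\]
is holomorphic for $|z|\leq\rho$. On the boundary circle we have $|z-t_k|\geq1$, and so \eqref{circle} gives
\[
|\varphi(z)|\leq\exp(O(\eta\Lambda))\,d_{ij}(t).
\]
By the maximum principle this holds on the whole disc. Finally,
\[
L_{ij}(z,b(z))=P(z)\varphi(z)+\sum_{k=1}^Jq_k\lambda_kc_k(z)P_k(z).
\]
For $|z|\leq\ell$, both $|P(z)|$ and $|c_k(z)P_k(z)|$ are at most $\exp(O(\eta\Lambda))$ by \eqref{T2}. This proves \eqref{near}. \qed

\section{Proof of Proposition \ref{large}}\label{seclarge}

A large algebraic integer of small discriminant must have conjugates that cluster. We need this in the following form.

\begin{lemma}\label{tree}
Let $\theta_1,\dots,\theta_n\in\CC$, with $n\geq3$. Put $d=\max|\theta_i-\theta_j|$, and suppose that $\Pi=\prod_{i<j}|\theta_i-\theta_j|\geq1$. Then there is a spanning tree $\cT$ on $\{1,\dots,n\}$ with
\[
\prod_{ij\in\cT}|\theta_i-\theta_j|\leq(r\Pi^3/d)^{1/n}.
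\]
\end{lemma}

\begin{proof}
Take a spanning tree of least total length, with edge lengths $a_1\geq\dots\geq a_r$. Delete its $k$ longest edges. Two points in different components are at distance at least $a_k$, as otherwise an exchange of edges would shorten the tree. There are $k+1$ components, so there are at least $(n-1)+\dots+(n-k)$ such pairs. This holds for every $k$, whence
\[
\Pi\geq\prod_{k=1}^ra_k^{\,n-k}
=\Bigl(\prod_{k=1}^ra_k\Bigr)^{n/2}\prod_{k<n/2}\Bigl(\frac{a_k}{a_{n-k}}\Bigr)^{n/2-k}
\geq\Bigl(\prod_{k=1}^ra_k\Bigr)^{n/2}\Bigl(\frac{a_1}{a_r}\Bigr)^{1/2}.
\]
It remains to note that $a_1\geq d/r$ and $a_r\leq\Pi^{1/\nu}\leq\Pi$.
\end{proof}

\begin{lemma}\label{indep}
Suppose that an admissible integer exists. Let $b\in\CC[z]^r$ be non-zero and let $\cT$ be a spanning tree. Then the functions $L_{ij}(z,b(z))$ with $ij\in\cT$ are linearly independent over $\CC$.
\end{lemma}

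\begin{proof}
The \'etale $\QQ(z)$-algebra obtained from $\cR$ at $u+zw$ specializes to an $S_n$-field, so its Galois group is $S_n$. Its monodromy group over $\CC(z)$ is a normal subgroup. This subgroup contains an odd permutation, because $\Delta(z)$ is not a square in $\CC[z]$. Hence the monodromy group is $S_n$.

Let $\beta=\sum b_a\omega_a$. By analytic continuation, the space
\[
\Bigl\{c\in\CC^n:\ \sum_ic_i=0,\ \sum_ic_i\,\sigma_i\beta=0\Bigr\}
\]
is a subrepresentation of the standard representation of $S_n$. It is a proper one, since otherwise every $L_{ij}(z,b(z))$ would vanish and \eqref{treedet} would give $b=0$. The standard representation is irreducible, so the space is zero. The lemma follows.
\end{proof}

Now consider a type of scale $\Lambda>\log H$ with at least $J$ members, and let $t$ be one of them. By the definition of the scale, $d(t)>\exp(\Lambda/2)$. Lemmas \ref{sizes} and \ref{tree} provide a tree $\cT$ with
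\begin{equation}\label{treeprod}
\prod_{ij\in\cT}d_{ij}(t)\leq H^{O(1)}\exp(-\Lambda/(2n)).
\end{equation}
Let $b$ be given by Proposition \ref{interp}, and let $W(z)$ be the Wronskian of the $r$ functions $L_{ij}(z,b(z))$ with $ij\in\cT$. By Lemma \ref{indep} it does not vanish identically. By Lemma \ref{conn}(1) and \eqref{treedet},
\[
W(z)=\pm\Delta(z)^{1/2}\det(b,\nabla b,\dots,\nabla^{r-1}b).
\]
Since $Q^j\nabla^jb\in\ZZ[z]^r$ for all $j$, it follows that
\[
U(z)=Q(z)^{r^2}\det(b,\nabla b,\dots,\nabla^{r-1}b)
\]
is a non-zero polynomial with integer coefficients. In particular $\max_{|z|=1}|U(z)|\geq1$.

On the other hand, \eqref{near} holds for $|z|\leq2$. Cauchy's estimates therefore give
\[
|W(z)|\ll\exp(rC\eta\Lambda)\prod_{ij\in\cT}d_{ij}(t)\qquad(|z|=1).
\]
Combining this with \eqref{Dlow} and \eqref{treeprod}, we obtain
\[
1\leq H^{O(1)}\exp\Bigl(rC\eta\Lambda-\frac{\Lambda}{2n}\Bigr).
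\]
If $\eta\leq1/(4nrC)$, this forces $\Lambda\ll\log H$. \qed

\section{Proof of Proposition \ref{small}}\label{secsmall}

We first show that an element of small index has no independent neighbour with comparable conjugate differences.

\begin{lemma}\label{gap}
Let $t$ be admissible and let $Y\geq1$ satisfy $(2m_tY)^{\nu^2}\leq H^{1/5}$. Suppose that $x\in\ZZ^r$ satisfies $|L_{ij}(t,x)|\leq Yd_{ij}(t)$ for all $i<j$. Then $x\in\QQ x_t$.
\end{lemma}

\begin{proof}
Put $\gamma_{ij}=L_{ij}(t,x)/L_{ij}(t,x_t)$. These numbers lie in the Galois closure of $R_{u+tw}\otimes\QQ$, whose group $S_n$ permutes them transitively. If $\gamma_{12}$ is rational, then they are all equal and $x=\gamma_{12}x_t$.

Suppose instead that $F=\QQ(\gamma_{12})\neq\QQ$. By \eqref{vand},
\[
I(u+tw;yx_t-x)=\pm m_t\prod_{i<j}(y-\gamma_{ij}),
\]
and the left side lies in $\ZZ[y]$. So $m_t\gamma_{12}$ is an algebraic integer of degree at most $\nu$ whose conjugates have modulus at most $m_tY$. Hence
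\[
|\Disc F|\leq(2m_tY)^{\nu^2}\leq H^{1/5}.
\]

Write $\Delta(t)=\kappa y_0^2$ with $\kappa$ squarefree. Every proper normal subgroup of $S_n$ lies in $A_n$, so the Galois closure of $F$ contains $\QQ(\sqrt\kappa)$. Thus every prime factor of $\kappa$ ramifies in $F$, and $|\kappa|\leq|\Disc F|\leq H^{1/5}$. This contradicts $u+tw\notin\cE$.
\end{proof}

Let $\eta$ be small enough for Proposition \ref{large}, and suppose also that
\begin{equation}\label{choice}
\nu^2(\delta+CC'\eta)\leq1/6 .
\end{equation}
Consider a type with at least $J$ members. Its scale is at most $C'\log H$. So the vector $b$ of Proposition \ref{interp} has degree $O_\eta(1)$ and coefficients of size $H^{O(1)}$. Apply Lemma \ref{gap} with $Y=H^{CC'\eta}$, which is permitted by \eqref{choice}. It shows that
\[
b(t)\in\QQ x_t\qquad\text{for every $t$ of this type.}
\]

Write $b=hb^*$, where $h\in\ZZ[z]$ and the entries of $b^*\in\ZZ[z]^r$ have no common complex zero. By the usual bound for factors of a polynomial, the coefficients of $b^*$ are at most $H^{O_\eta(1)}$.

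We claim that there is a positive integer $G\leq H^{O_\eta(1)}$ in the ideal generated by the entries of $b^*$. Take a non-zero entry $B_1$. If it is constant, the claim is clear. Otherwise, for some integer $j=O_\eta(1)$, the polynomial $B_2=\sum_aj^ab_a^*$ has no zero in common with $B_1$. Then $|B_2|$ will do if $B_2$ is constant, and the absolute value of the resultant of $B_1$ and $B_2$ will do if it is not.

Discard the $O_\eta(1)$ zeros of $h$. For each remaining $t$ the vector $x_t$ is primitive, so $b^*(t)=gx_t$ for some integer $g$, and $g$ divides $G$. Consequently
\begin{equation}\label{last}
I(u+tw;b^*(t))=\pm g^{\nu}m_t,\qquad g\mid G,\quad 1\leq m_t\leq H^\delta .
\end{equation}
By the divisor bound, the right side takes $O_{\eta,\delta}(H^{2\delta})$ values.

It remains to see that the left side of \eqref{last} is a non-constant polynomial in $t$. Let $p=\deg b^*$, and let $x^*\in\ZZ^r\setminus\{0\}$ be the coefficient of $z^p$ in $b^*$. By homogeneity, the coefficient of $t^{e(\nu-r)+\nu p}$ on the left side is $I(w;x^*)$. The $S_n$-field $R_w\otimes\QQ$ has no proper subfield other than $\QQ$. It is therefore generated by $\sum x_a^*\omega_a$, and so $I(w;x^*)\neq0$. Since $e(\nu-r)>0$, the polynomial is non-constant. Its degree is $O_\eta(1)$, so each value in \eqref{last} arises from $O_\eta(1)$ integers $t$. \qed

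\section{Proof of the main results}\label{final}

\subsection{Proof of Theorem \ref{family}}
Fix $\eta$ small enough for Proposition \ref{small}. This determines $J$ and $\tau$. Then fix $\delta\leq\tau/4$ small enough for the same proposition. By Lemma \ref{sizes}, for each $u\notin\cE$ with $|u|\leq2H$ the number of admissible $t$ is
\[
\ll H^{2\delta}\log H\ll\ell H^{-\delta}.
\]
Let $\mathcal B$ be the set counted in the theorem. If $v\in\mathcal B\setminus\cE$ and $1\leq t\leq\ell$, then $u=v-tw$ satisfies $|u|\leq2H$, and either $u\in\cE$ or $t$ is admissible for $u$. Counting the pairs $(v,t)$ and using Lemma \ref{exc}, we get
\[
\lfloor\ell\rfloor\cdot\#(\mathcal B\setminus\cE)\ll\ell H^{N-1/4}+\ell H^{N-\delta}.
\]
A second use of Lemma \ref{exc} gives $\#\mathcal B\ll H^{N-\delta}$. \qed

\subsection{Proof of Theorem \ref{index}}
We need the parametrizations of rings of rank at most five \cite{DF,B3,B4} and the associated counting theorems \cite{Dav,Bq,Bqq}. A uniform account is given in \cite{BH}.

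\begin{theorem}[Delone--Faddeev, Davenport, Bhargava]\label{param}
For $n=3,4,5$ there is a graded family of rank $n$, with $(N,e)=(4,1)$, $(12,2)$, $(40,5)$ respectively, and a group acting linearly on $\ZZ^N$, with the following properties.
\begin{enumerate}
\item The discriminant $\Delta$ is invariant and has degree $N$. The isomorphism class of $R_v$ depends only on the orbit of $v$, and every order in a field of degree $n$ occurs.
\item The action on $\{v\in\RR^N:0<|\Delta(v)|\leq1\}$ has a fundamental domain of finite volume $c_n$, with boundary of measure zero. The number of generic integral orbits with $|\Delta|\leq X$ is $(c_n+o(1))X$.
\end{enumerate}
\end{theorem}

Fields of degree $n$ have discriminants of both signs, so $\Delta$ is not a constant multiple of a square. Hence Theorem \ref{family} applies, with some exponent $\delta_0$.

Let $\varepsilon>0$. Choose a compact Jordan measurable set $\mathcal K$ in the interior of the fundamental domain with volume greater than $c_n-\varepsilon$. Let $B\geq1$ be such that $|v|\leq B$ on $\mathcal K$. The integer points of $X^{1/N}\mathcal K$ are pairwise inequivalent, and there are $(\operatorname{vol}\mathcal K+o(1))X$ of them. By Hilbert's irreducibility theorem all but $o(X)$ of them are generic. So all but at most $(\varepsilon+o(1))X$ of the generic orbits with $|\Delta|\leq X$ have a representative with $|v|\leq H$, where $H=BX^{1/N}$.

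By Theorem \ref{family}, only $O(H^{N-\delta_0})=o(X)$ of these representatives satisfy $m(R_v)\leq X^{\delta_0/N}$. Since $\varepsilon$ is arbitrary, the theorem holds with $\delta=\delta_0/N$. \qed

\subsection{Proof of Theorem \ref{main}}
Theorem \ref{index} deals with $S_n$-fields. The cyclic cubic fields, the quartic fields with group $A_4$ and the quintic fields with group other than $S_5$ number $o(X)$ in all (see \cite{DH,Bq,Bqq}). What remains is the case of a monogenic quartic field $K$ with a quadratic subfield $k$. We treat it by a familiar computation; compare \cite{Ka}.

Let $\cO_K=\ZZ[\theta]$. Number the conjugates of $\theta$ so that $\theta_1,\theta_2$ are conjugate over $k$, and put
\[
\alpha=(\theta_1-\theta_3)(\theta_2-\theta_4),\qquad\beta=(\theta_1-\theta_4)(\theta_2-\theta_3).
\]
Then $\alpha-\beta=(\theta_1-\theta_2)(\theta_3-\theta_4)$ and $\Disc K=(\alpha\beta)^2(\alpha-\beta)^2$. Both $\alpha\beta$ and $y=\alpha+\beta$ are rational integers. As $\cO_K=\cO_k[\theta]$, the relative discriminant of $K/k$ has norm $|\alpha-\beta|^2$. With $D=\Disc k$, the tower formula for discriminants gives $\alpha\beta=\pm D$. Therefore
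\[
\Disc K=D^2(y^2\mp4D).
\]
If $|\Disc K|\leq X$, then $|D|\leq X^{1/2}$, and for each $D$ there are $O(1+X^{1/2}/|D|)$ choices of $y$. By Kummer theory and genus theory, $k$ has $O_\varepsilon(X^\varepsilon)$ quadratic extensions with any given absolute discriminant up to $X$. These fields thus number $O_\varepsilon(X^{1/2+\varepsilon})$. \qed

\subsection{Proof of Corollary \ref{mordell}}
Let $k=y^2-x^3$ with $0<|k|\leq X$. The polynomial $z^3-3xz+2y$ has discriminant $-108k$. If its Galois group is $S_3$, then it defines a monogenic order of that discriminant, and Theorem \ref{index} leaves $o(X)$ values of $k$. If its group is cyclic of order $3$, then $-108k$ is a square, which leaves $O(X^{1/2})$ values.

Otherwise the polynomial has an integer root $a$. Factoring it and computing the discriminant gives
\[
-4k=g^2(3a^2-4g),\qquad g=a^2-x.
\]
Here $1\leq|g|\leq2X^{1/2}$, and for each $g$ there are $O(1+X^{1/2}/|g|)$ choices of $a$. This case contributes $O(X^{1/2}\log X)$ values of $k$. \qed

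\begin{thebibliography}{99}

\bibitem{AB} S. Akhtari and M. Bhargava, \emph{A positive proportion of Thue equations fail the integral Hasse principle}, Amer. J. Math. 141 (2019).

\bibitem{ABS1} L. Alp\"oge, M. Bhargava and A. Shnidman, \emph{A positive proportion of cubic fields are not monogenic yet have no local obstruction to being so}, arXiv:2011.01186.

\bibitem{ABS2} L. Alp\"oge, M. Bhargava and A. Shnidman, \emph{A positive proportion of quartic fields are not monogenic yet have no local obstruction to being so}, arXiv:2107.05514.

\bibitem{B3} M. Bhargava, \emph{Higher composition laws III}, Ann. of Math. 159 (2004).

\bibitem{Bq} M. Bhargava, \emph{The density of discriminants of quartic rings and fields}, Ann. of Math. 162 (2005).

\bibitem{B4} M. Bhargava, \emph{Higher composition laws IV}, Ann. of Math. 167 (2008).

\bibitem{Bqq} M. Bhargava, \emph{The density of discriminants of quintic rings and fields}, Ann. of Math. 172 (2010).

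\bibitem{BH} M. Bhargava and P. Harron, \emph{The equidistribution of lattice shapes of rings of integers in cubic, quartic, and quintic number fields}, Compos. Math. 152 (2016).

\bibitem{BSW} M. Bhargava, A. Shankar and X. Wang, \emph{Squarefree values of polynomial discriminants I}, Invent. Math. 228 (2022).

\bibitem{BM} B. J. Birch and J. R. Merriman, \emph{Finiteness theorems for binary forms with given discriminant}, Proc. London Math. Soc. 24 (1972).

\bibitem{Bom} E. Bombieri, \emph{On $G$-functions}, in Recent Progress in Analytic Number Theory, Vol. 2, Academic Press, 1981.

\bibitem{BP} E. Bombieri and J. Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem{Ch} S. Chan, \emph{Integral points on cubic twists of Mordell curves}, Math. Ann. 388 (2024).

\bibitem{CDO} H. Cohen, F. Diaz y Diaz and M. Olivier, \emph{Enumerating quartic dihedral extensions of $\QQ$}, Compositio Math. 133 (2002).

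\bibitem{Dav} H. Davenport, \emph{On the class-number of binary cubic forms I, II}, J. London Math. Soc. 26 (1951).

\bibitem{DH} H. Davenport and H. Heilbronn, \emph{On the density of discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A 322 (1971).

\bibitem{DF} B. N. Delone and D. K. Faddeev, \emph{The Theory of Irrationalities of the Third Degree}, Amer. Math. Soc., 1964.

\bibitem{EG} J.-H. Evertse and K. Gy\H{o}ry, \emph{Discriminant Equations in Diophantine Number Theory}, Cambridge University Press, 2017.

\bibitem{GPP} I. Ga\'al, A. Peth\H{o} and M. Pohst, \emph{On the resolution of index form equations in quartic number fields}, J. Symbolic Comput. 16 (1993).

\bibitem{Gy} K. Gy\H{o}ry, \emph{Sur les polyn\^omes \`a coefficients entiers et de discriminant donn\'e II}, Publ. Math. Debrecen 21 (1974).

\bibitem{HB} D. R. Heath-Brown, \emph{The density of rational points on curves and surfaces}, Ann. of Math. 155 (2002).

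\bibitem{Ka} A. C. Kable, \emph{Power bases in dihedral quartic fields}, J. Number Theory 76 (1999).

\bibitem{Sh} A. B. Shidlovskii, \emph{Transcendental Numbers}, de Gruyter, 1989.

\bibitem{Pre} \emph{Almost all binary forms of degree $\geq3$ fail to represent a fixed integer}, preprint, arXiv:2509.09934.

\end{thebibliography}

\end{document}
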